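\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmrk}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\vol}{\operatorname{Vol}}
\newcommand{\FR}{\operatorname{FillRad}}
\newcommand{\sys}{\operatorname{sys}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Ric}{\operatorname{Ric}}

\begin{document}

\title[The Filling Radius in High Dimensions]{The Filling Radius and the Round Sphere\\ in High Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compare closed Riemannian $n$-manifolds with round models as $n\to\infty$. We prove that the filling radius of any such manifold is at most $4/\pi+o(1)$ times that of the round sphere of the same volume, and that the systole of any metric on $\RP^n$ is at most $4/\pi+o(1)$ times that of the round metric of the same volume. The bounds in the literature exceed the round values by a factor of order $\sqrt n$. We do not decide whether $4/\pi$ can be replaced by $1$.

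When $\Ric\ge n-1$ we prove that the filling radius is at most $\pi/4+o(1)$. This is asymptotically sharp, so Wilhelm's comparison theorem for sectional curvature holds asymptotically for Ricci curvature.

All three proofs deform the manifold inside a simplex of probability measures. The volume estimates come from a bound on the Morse index of the entropy.
\end{abstract}

\maketitle

\noindent{\bf Contents:}

\smallskip
\noindent{\bf Section 1:} Introduction

\noindent{\bf Section 2:} Probability Measures on a Manifold

\noindent{\bf Section 3:} The Morse Theory of the Entropy

\noindent{\bf Section 4:} From Measures to $L^\infty$

\noindent{\bf Section 5:} Comparison with the Round Metrics

\noindent{\bf Appendix:} Examples

\section{Introduction}

\subsection{A Brief History}

In 1952, Pu proved that among all metrics of a given area on $\RP^2$, the round metric has the largest systole \cite{Pu}. Here the systole, $\sys(M)$, is the length of a shortest noncontractible loop. Whether the same is true on $\RP^n$ for $n\ge 3$ is a long-standing problem. See \cite{Gr96} for a survey of the subject.

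In 1983, Gromov introduced the filling radius. He proved
\begin{equation}\label{eq-gromov}
\FR(M^n)\le c_n\vol(M^n)^{1/n}
\end{equation}
for all closed Riemannian manifolds, and $\sys(M)\le 6\FR(M)$ for the essential ones \cite{Gr83}. For submanifolds of Euclidean space, Bombieri--Simon showed that the analogue of (\ref{eq-gromov}) is extremized by round spheres \cite{BS}. Katz computed
\begin{equation}\label{eq-katz}
\FR(S^n)=\tfrac12\arccos\left(-\tfrac1{n+1}\right)=\tfrac\pi4+O\left(\tfrac1n\right)
\end{equation}
for the unit sphere \cite{Katz}, so the best constant in (\ref{eq-gromov}) is at least of order $\sqrt n$.

Gromov's constant grows superexponentially. After work of Wenger, Guth and Papasoglu \cite{We,Guth,Pap}, Nabutovsky proved
\[
\FR(M)\le (n!/2)^{1/n}\vol(M)^{1/n}
\quad\text{and}\quad
\sys(M)\le 2(n!/2)^{1/n}\vol(M)^{1/n},
\]
the latter for essential $M$ \cite{Nab}. For $\RP^n$ one also has Nakamura's bound $\sys^n\le n!\vol$ \cite{Nak}. These constants grow linearly in $n$. Nabutovsky records the expectation that the optimal ones grow like $\sqrt n$.

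One may also compare $M$ with the sphere by fixing a curvature bound rather than the volume. In 1992, Wilhelm proved that $\FR(M^n)\le\FR(S^n)$ when the sectional curvature of $M$ is at least $1$ \cite{Wil}. If one only assumes $\Ric\ge n-1$, then Myers' theorem and Katz's inequality $\FR\le\diam/3$ give the bound $\pi/3$. We know of no better bound in the literature.

\subsection{An Overview}

Throughout, $M$ is a closed connected Riemannian manifold of dimension $n\ge2$. We prove three theorems.

\begin{thm}\label{thm-vol}
For every $M$,
\[
\FR(M)\le\frac{\sqrt n+\sqrt{\log(40n+40)}}{\sqrt{2\pi e}}\,\vol(M)^{1/n}.
\]
\end{thm}

The right hand side is $4/\pi+o(1)$ times the filling radius of the round sphere with the same volume as $M$ [Example~\ref{ex-sphere}]. Note that $4/\pi<1.28$.

\begin{thm}\label{thm-sys}
If $M$ is essential and has finite fundamental group $\Gamma$, then
\[
\sys(M)\le 4\sqrt{\frac{n}{2\pi e}}\,\big(|\Gamma|\vol(M)\big)^{1/n}.
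\]
\end{thm}

For $M=\RP^n$ the right hand side is $4/\pi+o(1)$ times the systole of the round metric of the same volume [Example~\ref{ex-rp}]. For arbitrary essential manifolds we obtain the factor $6/\pi+o(1)$ [Corollary~\ref{cor-essential}].

\begin{thm}\label{thm-ricci}
If $\Ric\ge n-1$ on $M$, then
\[
\FR(M)\le\frac\pi4+\sqrt{\frac{\log(5n+5)}{2n-2}}.
\]
\end{thm}

By (\ref{eq-katz}), the constant $\pi/4$ is optimal. Theorems~\ref{thm-vol} and~\ref{thm-sys} determine the order of growth of the optimal constants, but they fall short of proving that the round metrics are extremal. We locate the loss in Remark~\ref{rmrk-open}.

In Section~\ref{sect-measures} we map $M$ into a simplex of probability measures, sending each point to a narrow Gaussian around it. A Gaussian of width $\varepsilon$ has entropy $H\approx n\log(\sqrt{2\pi e}\,\varepsilon)$. We turn this around and assign to any measure a width, $\sigma\approx e^{H/n}/\sqrt{2\pi e}$. The width is bounded in terms of the volume, because $H\le\log\vol(M)$.

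In Section~\ref{sect-morse} we consider the measures for which all distance functions have variance less than $\sigma^2$, and for which two random points have mean distance less than $2\sqrt n\,\sigma$. The narrow Gaussians have these properties. By Bessel's inequality, the entropy restricted to this set has only critical points of index less than $n$. So the fundamental class of $M$ dies there [Theorem~\ref{thm-morse} and Proposition~\ref{prop-admissible}].

In Section~\ref{sect-sampling} we convert a filling by measures into a filling in $L^\infty(M)$. It suffices that most pairs of points, rather than all pairs, are close [Theorem~\ref{thm-extension}]. In Section~\ref{sect-proofs} we prove the three theorems.

\subsection{Background and Sources}

For the filling radius we refer to \cite{Gr83}, and for Morse theory to \cite{Milnor}. Mapping a manifold into a space of measures is familiar from Besson--Courtois--Gallot \cite{BCG}. Spaces of measures filtered by mean distance are studied in \cite{AMMW}. Bounding a Morse index through the traces of the Hessian on $n$-planes goes back to Sha and Wu \cite{Sha,Wu}. The relation between neighborhoods in $L^\infty$ and Vietoris--Rips complexes is developed in \cite{LMO}. Concentration of measure under positive Ricci curvature is classical \cite{GM}. We also use a connectivity theorem for simplicial complexes, which we state and credit in Section~\ref{sect-sampling}.

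\section{Probability Measures on a Manifold}\label{sect-measures}

In Subsection~\ref{sub-fr} we review Gromov's definitions. In Subsection~\ref{sub-simplex} we introduce a finite dimensional simplex of measures, and in Subsection~\ref{sub-gauss} we map $M$ into it.

\subsection{Reviewing the Filling Radius}\label{sub-fr}

Let $\iota:M\to L^\infty(M)$, $\iota(x)=d(x,\cdot)$, be the Kuratowski embedding. It preserves distances. Let $N_r$ be the open $r$-neighborhood of $\iota(M)$. We take the fundamental class $[M]$ with coefficients in $\Z$ if $M$ is orientable, and in $\Z_2$ otherwise.

\begin{defn}[Gromov]
The {\bf filling radius}, $\FR(M)$, is the infimum of all $r>0$ such that $\iota_*[M]=0$ in $H_n(N_r)$. The manifold is {\bf essential} if the classifying map $M\to K(\pi_1(M),1)$ sends $[M]$ to a nonzero class.
\end{defn}

\subsection{The Simplex of Measures}\label{sub-simplex}

A {\bf partition of mesh $\eta$} is a partition of $M$ into Borel sets $A_1,\dots,A_N$ of diameter at most $\eta$ and volume $\mu_i>0$, together with points $x_i\in A_i$. We write $d_{ij}=d(x_i,x_j)$ and
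\[
\Delta=\Big\{p\in\R^N:\ p_i>0,\ \sum_i p_i=1\Big\}.
\]

\begin{defn}
The {\bf entropy} of $p\in\Delta$ is $H(p)=-\sum_i p_i\log(p_i/\mu_i)$. We also set
\[
m_j(p)=\sum_i p_id_{ij},\qquad
v_j(p)=\sum_i p_id_{ij}^2-m_j(p)^2,\qquad
W(p)=\sum_{i,j}p_ip_jd_{ij}.
\]
\end{defn}

Thus $m_j$ and $v_j$ are the mean and the variance of the distance to $x_j$, and $W$ is the mean distance between two independent points. By Jensen's inequality,
\begin{equation}\label{eq-maxent}
H(p)\le\log\vol(M).
\end{equation}
Tangent vectors to $\Delta$ are vectors $\xi\in\R^N$ with $\sum_i\xi_i=0$. All Hessians below are taken in the affine structure of $\Delta$. The Hessian of $-H$ is the {\bf Fisher metric},
\[
J_p(\xi,\xi)=\sum_i\xi_i^2/p_i.
\]
An {\bf $n$-frame} at $p$ is a $J_p$-orthonormal family of tangent vectors $\xi^1,\dots,\xi^n$.

\subsection{The Gaussian Map}\label{sub-gauss}

For each $\varepsilon>0$ choose a partition of mesh $\varepsilon^2$. Given $x\in M$, let
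\[
f_x(y)=Z_x^{-1}e^{-d(x,y)^2/2\varepsilon^2},
\]
where $Z_x$ is chosen so that $\int_M f_x=1$. The {\bf Gaussian map} is the continuous map
\[
\varphi:M\to\Delta,\qquad \varphi_i(x)=\int_{A_i}f_x .
\]

\begin{lem}\label{lem-gauss}
Fix $M$. As $\varepsilon\to0$ we have, uniformly in $x$ and $j$,
\begin{align}
e^{H(\varphi(x))/n}&\ge(1-o(1))\sqrt{2\pi e}\,\varepsilon,\label{eq-g1}\\
v_j(\varphi(x))&\le(1+o(1))\,\varepsilon^2,\label{eq-g2}\\
\sum_i\varphi_i(x)\,d(x,x_i)&\le(1+o(1))\sqrt n\,\varepsilon.\label{eq-g3}
\end{align}
\end{lem}

\begin{proof}
Let $Y$ be a random point with density $f_x$. Write $Y=\exp_x(\varepsilon w)$, with $\varepsilon w$ in the open domain of $T_xM$ bounded by the cut locus. On that domain the Jacobian of $\exp_x$ is bounded, and it tends to $1$ at the origin, uniformly in $x$. Let $q$ be the density of $w$, and let $\gamma$ be the standard Gaussian density on $T_xM$. By dominated convergence,
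\begin{equation}\label{eq-conv}
Z_x=(1+o(1))(2\pi\varepsilon^2)^{n/2}
\quad\text{and}\quad
\int(1+|w|^2)\,|q-\gamma|\,dw=o(1),
\end{equation}
uniformly in $x$. In particular $\mathbb E\,d(x,Y)^2=(1+o(1))n\varepsilon^2$. Replacing $Y\in A_i$ by $x_i$ moves it by at most $\varepsilon^2$, so we have (\ref{eq-g3}).

Applying Jensen's inequality on each $A_i$,
\[
H(\varphi(x))\ge-\int_M f_x\log f_x
=\log Z_x+\frac{\mathbb E\,d(x,Y)^2}{2\varepsilon^2}
=\frac n2\log(2\pi e\varepsilon^2)+o(1).
\]
This is (\ref{eq-g1}).

Finally let $u=d(x_j,\cdot)$ and $\tilde u(w)=\big(u(\exp_x\varepsilon w)-u(x)\big)/\varepsilon$, defined on all of $T_xM$. Then $|\tilde u(w)|\le|w|$. If the sectional curvatures of $M$ lie in $[-k^2,k^2]$, the Jacobi equation gives $|\nabla\tilde u(w)|\le e^{k\varepsilon|w|}$ almost everywhere. Let $c=\int\tilde u\,\gamma$, so that $|c|\le\sqrt n$. The Gaussian Poincar\'e inequality states that $\int(\tilde u-c)^2\gamma\le\int|\nabla\tilde u|^2\gamma$. With (\ref{eq-conv}) it gives
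\[
\int(\tilde u-c)^2q\le\int e^{2k\varepsilon|w|}\gamma+\int(|w|+\sqrt n)^2|q-\gamma|=1+o(1).
\]
So $u(Y)$ has standard deviation at most $(1+o(1))\varepsilon$. Replacing $Y$ by $x_i$ changes this by at most $\varepsilon^2$, and we have (\ref{eq-g2}).
\end{proof}

\begin{rmrk}\label{rmrk-equivariant}
Suppose a finite group $\Gamma$ acts freely on $M$ by isometries. Lifting a fine partition of $M/\Gamma$, we may assume that $\Gamma$ permutes the pairs $(A_i,x_i)$. Then $\Gamma$ acts on $\Delta$ by permuting coordinates. It preserves $H$ and $W$, it permutes the functions $m_j$ and $v_j$, and $\varphi$ is equivariant.
\end{rmrk}

\section{The Morse Theory of the Entropy}\label{sect-morse}

In Subsection~\ref{sub-admissible} we describe a class of inequalities which cut out subsets of $\Delta$ carrying no $n$ dimensional homology [Theorem~\ref{thm-morse}]. That subsection does not use the metric on $M$. In Subsection~\ref{sub-constraints} we produce such inequalities from the distance function [Proposition~\ref{prop-admissible}].

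\subsection{Admissible Constraints}\label{sub-admissible}

\begin{defn}\label{def-admissible}
Let $\{\rho_a(p,h)\}$ be a finite family of smooth functions on $\Delta\times\R$, and let
\[
\Omega=\{p\in\Delta:\ \rho_a(p,H(p))<0\text{ for all }a\}.
\]
The family is {\bf admissible} if for every $a$, every $p\in\Omega$ and every $n$-frame at $p$,
\begin{equation}\label{eq-admissible}
\sum_{k=1}^n D_p^2\rho_a(\xi^k,\xi^k)\ \ge\ n\,\partial_h\rho_a
\qquad\text{at }(p,H(p)).
\end{equation}
Here $D_p^2$ is the Hessian in $p$ with $h$ held fixed.
\end{defn}

\begin{thm}\label{thm-morse}
Let $\{\rho_a\}$ be admissible. Let $\Gamma$ be a group of coordinate permutations, possibly trivial, which preserves $H$, permutes the $\rho_a$ and acts freely on $\Omega$. Then every compact set $C\subset\Omega$ lies in a $\Gamma$-invariant open set $O\subset\Omega$ such that $O/\Gamma$ has the homotopy type of a finite CW complex of dimension at most $n-1$.
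\end{thm}

\begin{proof}
We first replace the family by a single constraint. Choose $\epsilon_0>0$ such that $p_i>\epsilon_0$ on $C$ for all $i$, and add the functions $\epsilon_0-p_i$ to the family. They satisfy (\ref{eq-admissible}) with equality. So we may assume that $\Omega$ has compact closure in $\Delta$. Let
\[
\Psi(p,h)=\sum_a e^{K\rho_a(p,h)},\qquad \psi(p)=\Psi(p,H(p)),
\]
with $K>0$ so large that $\psi<1/2$ on $C$. Note that $\{\psi<1\}\subset\Omega$. By Sard's theorem, $\psi$ has a regular value $c\in(1/2,1)$. Let
\[
O=\{\psi<c\}\subset D=\{\psi\le c\}\subset\Omega .
\]
Then $C\subset O$, and $D$ is compact. Since $D^2_p e^{K\rho_a}\ge Ke^{K\rho_a}D^2_p\rho_a$, admissibility gives
\begin{equation}\label{eq-Psi}
\sum_kD^2_p\Psi(\xi^k,\xi^k)\ge n\,\Psi_h
\end{equation}
for all $n$-frames at points of $D$.

Let $\xi$ be a $J_p$-unit vector and $b=dH(\xi)$. As $D^2H=-J$, the chain rule gives
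\[
D^2\psi(\xi,\xi)=D^2_p\Psi(\xi,\xi)-\Psi_h+2b\,D_p\Psi_h(\xi)+b^2\,\Psi_{hh}.
\]
By compactness there is a constant $B$ such that the last two terms together are at least $-B|b|$ on $D$. Writing $b_k=dH(\xi^k)$ and applying (\ref{eq-Psi}), we have
\begin{equation}\label{eq-psi}
\sum_kD^2\psi(\xi^k,\xi^k)\ge-B\sum_k|b_k|\qquad\text{on }D.
\end{equation}

For $0<t\le1$ consider the $\Gamma$-invariant function
\[
F=-H-t\log(c-\psi)\qquad\text{on }O.
\]
Its sublevel sets are compact. Let $\alpha=t/(c-\psi)>0$. Then
\[
dF=-dH+\alpha\,d\psi,\qquad D^2F=J+\alpha\,D^2\psi+\frac{\alpha^2}{t}\,d\psi\otimes d\psi .
\]

We claim that $\alpha\le A$ at all critical points of $F$, with $A$ independent of $t$. Since $c$ is a regular value and $D$ is compact, there is $c_1<c$ such that $d\psi\neq0$ on $\{c_1\le\psi\le c\}$. At a critical point in this compact set, $\alpha=|dH|/|d\psi|$ is bounded. Elsewhere $\alpha\le1/(c-c_1)$. This proves the claim. It also shows that the critical points lie in the compact set $\{\psi\le c-t/A\}$.

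At a critical point $\alpha\,d\psi=dH$. So for any $n$-frame there, (\ref{eq-psi}) gives
\[
\sum_kD^2F(\xi^k,\xi^k)\ \ge\ n+\sum_k\Big(\frac{b_k^2}{t}-AB|b_k|\Big)\ \ge\ n\Big(1-\frac{tA^2B^2}{4}\Big).
\]
Fix $t$ so small that the right hand side is positive. Then at every critical point, $D^2F$ has at most $n-1$ nonpositive eigenvalues.

This last property is open, and the critical set is compact. So a compactly supported $C^2$-small perturbation of the function induced by $F$ on the manifold $O/\Gamma$ is a Morse function with finitely many critical points, all of index at most $n-1$. Its sublevel sets are still compact. By \cite[Theorem 3.5]{Milnor}, $O/\Gamma$ has the homotopy type of a CW complex with one cell of dimension $k$ for each critical point of index $k$.
\end{proof}

\subsection{Constraints Defined by the Distance}\label{sub-constraints}

Fix $\kappa>(2\pi e)^{-1/2}$ and $\lambda>0$. Let $\sigma=\sigma(h)=\kappa e^{h/n}$. We consider the following functions, where $j=1,\dots,N$:
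\begin{align}
\rho_j&=v_j(p)-\sigma^2,\label{eq-c1}\\
\rho_0&=W(p)-2\sqrt n\,\sigma,\label{eq-c2}\\
\hat\rho_j&=\sum_ip_ie^{\lambda d_{ij}}-2\exp\Big(\lambda m_j(p)+\frac{\lambda^2\sigma^2}2\Big).\label{eq-c3}
\end{align}
From now on $\Omega$ is the set cut out by these functions as in Definition~\ref{def-admissible}. By (\ref{eq-maxent}),
\begin{equation}\label{eq-sigmastar}
\sigma(H(p))\le\sigma_*:=\kappa\vol(M)^{1/n},
\qquad\text{so}\qquad W<2\sqrt n\,\sigma_*\ \text{ on }\Omega .
\end{equation}

\begin{prop}\label{prop-admissible}
The family (\ref{eq-c1})--(\ref{eq-c3}) is admissible. If $\varepsilon$ is sufficiently small, then the Gaussian map takes $M$ into $\Omega$.
\end{prop}

\begin{proof}
Let $p\in\Omega$, $h=H(p)$, and let $\xi^1,\dots,\xi^n$ be an $n$-frame at $p$. The functions $Z_k(i)=\xi^k_i/p_i$ are orthonormal in $L^2(p)$ and have mean zero. Let
\[
c_{kj}=dm_j(\xi^k)=\sum_ip_iZ_k(i)\,d_{ij}.
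\]
These are Fourier coefficients of the function $i\mapsto d_{ij}-m_j$. By Bessel's inequality and $\rho_j<0$,
\begin{equation}\label{eq-bessel}
\sum_kc_{kj}^2\le v_j(p)<\sigma^2\qquad\text{for all }j.
\end{equation}
We check (\ref{eq-admissible}) for each type of constraint, using $n\,\partial_h\sigma=\sigma$.

The function $v_j$ is a linear function minus $m_j^2$. So
\[
\sum_kD^2_p\rho_j(\xi^k,\xi^k)=-2\sum_kc_{kj}^2\ge-2\sigma^2=n\,\partial_h\rho_j .
\]
For $\rho_0$ we apply the Cauchy--Schwarz inequality and (\ref{eq-bessel}):
\begin{align}
\sum_kD^2_p\rho_0(\xi^k,\xi^k)&=2\sum_{j,k}p_jZ_k(j)\,c_{kj}\notag\\
&\ge-2\Big(\sum_{j,k}p_jZ_k(j)^2\Big)^{1/2}\Big(\sum_{j,k}p_jc_{kj}^2\Big)^{1/2}\label{eq-loss}\\
&\ge-2\sqrt n\,\sigma=n\,\partial_h\rho_0.\notag
\end{align}
Finally, write $E_j=\exp(\lambda m_j+\lambda^2\sigma^2/2)$. The first term of $\hat\rho_j$ is linear in $p$, so
\[
\sum_kD^2_p\hat\rho_j(\xi^k,\xi^k)=-2\lambda^2E_j\sum_kc_{kj}^2\ge-2\lambda^2E_j\sigma^2=n\,\partial_h\hat\rho_j .
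\]
Thus the family is admissible.

Now let $p=\varphi(x)$. Since $\kappa\sqrt{2\pi e}>1$, (\ref{eq-g1}) shows that $\sigma(H(p))\ge(1+\beta)\varepsilon$ for some fixed $\beta>0$ and all small $\varepsilon$. So $\rho_j<0$ by (\ref{eq-g2}). By the triangle inequality $W(p)\le2\sum_ip_i\,d(x,x_i)$, so $\rho_0<0$ by (\ref{eq-g3}). Since $|d_{ij}-m_j|\le\diam(M)$ and $v_j\to0$ uniformly, $\sum_ip_ie^{\lambda(d_{ij}-m_j)}\to1$ uniformly. So $\hat\rho_j<0$ as well.
\end{proof}

The constraints (\ref{eq-c3}) are included to obtain the following tail estimate.

\begin{lem}\label{lem-tail}
For $p\in\Omega$ and $s>0$,
\[
\sum_{d_{ij}\ge 2\sqrt n\,\sigma_*+s}p_ip_j\ <\ 4\exp(\lambda^2\sigma_*^2-\lambda s).
\]
\end{lem}

\begin{proof}
Let $T=2\exp(\lambda^2\sigma_*^2/2)$. Since $\hat\rho_j<0$, we have $\sum_ip_ie^{\lambda(d_{ij}-m_j)}<T$ for all $j$. As $m_j-W=\sum_ip_i(d_{ij}-m_i)$, Jensen's inequality gives
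\[
\sum_jp_je^{\lambda(m_j-W)}\le\sum_ip_i\sum_jp_je^{\lambda(d_{ij}-m_i)}<T.
\]
Therefore
\[
\sum_{i,j}p_ip_je^{\lambda(d_{ij}-W)}=\sum_jp_je^{\lambda(m_j-W)}\sum_ip_ie^{\lambda(d_{ij}-m_j)}<T^2 .
\]
Now apply Markov's inequality and (\ref{eq-sigmastar}).
\end{proof}

\section{From Measures to $L^\infty$}\label{sect-sampling}

A finite subset of $M$ of diameter less than $r$ lies in a ball of radius $r/2$ in $L^\infty(M)$. Our measures have full support, and we only know that most pairs of points are within distance $r$. In this section we show that this is enough for families of dimension $n+1$. Throughout the section,
\[
\delta=\frac1{10n+10}.
\]

\subsection{The Extension Theorem}

\begin{defn}
A measure $p\in\Delta$ is {\bf $r$-tight} if $\sum_{d_{ij}\ge r}p_ip_j<\delta$. The Gaussian map is {\bf $r$-local} if $\varepsilon^2<r/4$ and
\[
\sum_{i:\ d(x,x_i)\ge r/2}\varphi_i(x)<\delta/2\qquad\text{for all }x\in M.
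\]
\end{defn}

Given $r>0$, the Gaussian map is $r$-local for all small $\varepsilon$, by (\ref{eq-g3}) and Markov's inequality. In that case each $\varphi(x)$ is $r$-tight.

\begin{thm}\label{thm-extension}
Suppose $\varphi$ is $r$-local. Let $L$ be a finite simplicial complex of dimension at most $n+1$ which contains a triangulation of $M$ as a subcomplex. Suppose $\varphi$ extends to a continuous map $g:L\to\Delta$ all of whose values are $r$-tight. Then $\iota$ extends to a continuous map $L\to N_{r/2}$.
\end{thm}

\subsection{Conic Complexes}

To prove Theorem~\ref{thm-extension} we apply the following result. For flag complexes, which is the only case we need, it goes back to Meshulam and Chudnovsky; see \cite{Mesh} and \cite[Theorem 3.1]{Kahle}. We state it as in Barmak \cite{Barmak}.

\begin{thm}\label{thm-conic}
If every subcomplex of a simplicial complex with at most $2n+2$ vertices lies in the closed star of some vertex, then the complex is $n$-connected.
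\end{thm}

Let $B_i\subset N_{r/2}$ be the open ball of radius $r/2$ about $\iota(x_i)$ in $L^\infty(M)$.

\begin{lem}\label{lem-balls}
Let $G\subset\{1,\dots,N\}$ be nonempty. Suppose that for any $i_1,\dots,i_{2n+2}\in G$ there is $j\in G$ with $d_{ji_l}<r$ for all $l$. Then $\bigcup_{i\in G}B_i$ is $n$-connected.
\end{lem}

\begin{proof}
The balls $B_i$, $i\in S$, have a common point if and only if $d_{ij}<r$ for all $i,j\in S$. Indeed, in that case
\[
\tfrac12\Big(\max_{i\in S}\iota(x_i)+\min_{i\in S}\iota(x_i)\Big)
\]
is a common point, and the converse is the triangle inequality. The balls are open and convex. By the nerve theorem \cite[Corollary 4G.3]{Hatcher}, their union is homotopy equivalent to the flag complex on $G$ whose edges are the pairs with $d_{ij}<r$. Any subcomplex with vertices among $i_1,\dots,i_{2n+2}$ lies in the closed star of $j$. So Theorem~\ref{thm-conic} applies.
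\end{proof}

We now prove Theorem~\ref{thm-extension}:

\begin{proof}
Let $\theta=1/(4n+4)$. For $p\in\Delta$ let
\[
G(p)=\Big\{i:\ \sum_{j:\ d_{ij}\ge r}p_j\le\theta\Big\}.
\]
If $p$ is $r$-tight, then by Markov's inequality the complement of $G(p)$ has $p$-measure at most $\delta/\theta=2/5$.

Subdivide $L$ so that the simplices of $M$ have diameter less than $r/4$, and so that
\[
\sum_i|g_i(a)-g_i(a')|\le\theta/10
\]
whenever $a,a'$ are vertices of a common simplex. For a simplex $\tau$ let $G(\tau)$ be the union of the sets $G(g(a))$ over the vertices $a$ of $\tau$, and let
\[
U(\tau)=\bigcup_{i\in G(\tau)}B_i .
\]
If $\tau'$ is a face of $\tau$, then $U(\tau')\subset U(\tau)$.

We claim that $U(\tau)$ is $n$-connected. Fix a vertex $a$ of $\tau$ and let $p=g(a)$. For every $i\in G(\tau)$, the set $\{j:d_{ij}\ge r\}$ has $p$-measure at most $11\theta/10$. Since
\[
(2n+2)\cdot\frac{11\theta}{10}+\frac25=\frac{19}{20}<1,
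\]
no $2n+2$ such sets can cover $G(p)$. As $G(p)\subset G(\tau)$, the claim follows from Lemma~\ref{lem-balls}.

Next we claim that $\iota(\tau)\subset U(\tau)$ when $\tau\subset M$. Let $a$ be a vertex of $\tau$, and choose $i$ with $a\in A_i$. Then $d(a,x_i)<r/4$, so $d_{ij}\ge r$ implies $d(a,x_j)\ge r/2$. Since $\varphi$ is $r$-local and $\delta/2<\theta$, we have $i\in G(\varphi(a))$. Every point of $\tau$ is at distance less than $r/2$ from $x_i$, so $\iota(\tau)\subset B_i\subset U(\tau)$.

We now extend $\iota$ over the remaining simplices in order of increasing dimension, mapping each $\tau$ into $U(\tau)$. At each step the boundary of $\tau$ is a sphere of dimension at most $n$ which has already been mapped into $U(\tau)$, so the extension exists.
\end{proof}

\section{Comparison with the Round Metrics}\label{sect-proofs}

We prove Theorem~\ref{thm-sys} first, since it does not need Section~\ref{sect-sampling}. We then prove Theorems~\ref{thm-vol} and~\ref{thm-ricci}, and close with what remains open.

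\subsection{The Systole}

We prove Theorem~\ref{thm-sys}:

\begin{proof}
We apply Sections~\ref{sect-measures} and~\ref{sect-morse} to the universal cover $\tilde M$, with a $\Gamma$-invariant partition as in Remark~\ref{rmrk-equivariant}. Fix $\kappa>(2\pi e)^{-1/2}$ and $\lambda=1$. Here
\[
\sigma_*=\kappa\big(|\Gamma|\vol(M)\big)^{1/n}.
\]
By Proposition~\ref{prop-admissible} we may choose $\varepsilon$ so that $\varphi(\tilde M)\subset\Omega$. Suppose that $\sys(M)\ge4\sqrt n\,\sigma_*$.

We claim that $\Gamma$ acts freely on $\Omega$. If $\gamma\ne1$ fixes $p\in\Delta$, then
\[
2W(p)=\sum_{i,j}p_ip_j\big(d(x_i,x_j)+d(x_i,\gamma x_j)\big)\ge\sum_jp_j\,d(x_j,\gamma x_j)\ge\sys(M).
\]
So $p\notin\Omega$ by (\ref{eq-sigmastar}).

Apply Theorem~\ref{thm-morse} with $C=\varphi(\tilde M)$. The equivariant map $\varphi$ descends to a map $M\to O/\Gamma$, which pulls the principal $\Gamma$-bundle $O\to O/\Gamma$ back to $\tilde M\to M$. So the classifying map $M\to K(\Gamma,1)$ factors up to homotopy through $O/\Gamma$. Since $H_n(O/\Gamma)=0$ with any coefficients, $M$ is not essential, which is a contradiction.

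Thus $\sys(M)<4\sqrt n\,\sigma_*$. Now let $\kappa\to(2\pi e)^{-1/2}$.
\end{proof}

\subsection{Filling Radius and Volume}

We prove Theorem~\ref{thm-vol}:

\begin{proof}
Fix $\kappa>(2\pi e)^{-1/2}$, let $\sigma_*=\kappa\vol(M)^{1/n}$, and set
\[
\ell=\sqrt{\log(40n+40)},\qquad \lambda=\ell/\sigma_*,\qquad r=2\sigma_*(\sqrt n+\ell).
\]
Taking $s=2\sigma_*\ell$ in Lemma~\ref{lem-tail}, the right hand side there is $4e^{-\ell^2}=\delta$. So every $p\in\Omega$ is $r$-tight. Choose $\varepsilon$ so small that $\varphi$ is $r$-local and $\varphi(M)\subset\Omega$.

By Theorem~\ref{thm-morse} with $\Gamma$ trivial, $\varphi(M)$ lies in an open set $O\subset\Omega$ with the homotopy type of a finite complex $Q$ of dimension at most $n-1$. We may take $Q$ to be simplicial \cite[Theorem 2C.5]{Hatcher}. So $\varphi$ is homotopic in $O$ to a composition $M\to Q\to O$, in which the first map is simplicial for some triangulation of $M$.

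Let $L$ be the simplicial mapping cylinder of $M\to Q$. It has dimension $n+1$, contains $M$, and deformation retracts to $Q$. The composition $L\to Q\to O$ restricts on $M$ to a map homotopic to $\varphi$. By the homotopy extension property, $\varphi$ itself extends to a map $g:L\to O$.

By Theorem~\ref{thm-extension}, $\iota$ extends to a map $L\to N_{r/2}$. Since $H_n(L)=0$, we have $\iota_*[M]=0$ in $H_n(N_{r/2})$. Thus $\FR(M)\le\sigma_*(\sqrt n+\ell)$, and we let $\kappa\to(2\pi e)^{-1/2}$.
\end{proof}

Combining this with Gromov's inequality $\sys\le6\FR$ \cite[Lemma 1.2.B]{Gr83}, we obtain:

\begin{cor}\label{cor-essential}
Every essential $M$ satisfies
\[
\sys(M)\le\frac{6\big(\sqrt n+\sqrt{\log(40n+40)}\big)}{\sqrt{2\pi e}}\,\vol(M)^{1/n}.
\]
\end{cor}

Taking barycenters in place of Theorem~\ref{thm-extension}, we obtain a bound in every Banach space:

\begin{cor}
Let $f$ be a $1$-Lipschitz map from $M$ to a Banach space, and let $R>2\sqrt{n/(2\pi e)}\,\vol(M)^{1/n}$. Then $f_*[M]$ vanishes in the open $R$-neighborhood of $f(M)$.
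\end{cor}

\begin{proof}
Choose $\kappa$ so that $2\sqrt n\,\sigma_*=R$, and let $b(p)=\sum_ip_if(x_i)$. For $p\in\Omega$,
\[
\min_j\|b(p)-f(x_j)\|\le\min_jm_j(p)\le W(p)<R.
\]
So $b$ maps $\Omega$ into the $R$-neighborhood. By Proposition~\ref{prop-admissible} and Theorem~\ref{thm-morse}, $\varphi_*[M]=0$ in $H_n(\Omega)$ for small $\varepsilon$. By (\ref{eq-g3}) we may also assume that $\|b\circ\varphi-f\|<R$ on $M$. Then the linear homotopy from $b\circ\varphi$ to $f$ stays in the neighborhood.
\end{proof}

\subsection{Ricci Curvature}

We prove Theorem~\ref{thm-ricci}:

\begin{proof}
Fix $t>\sqrt{2\log(5n+5)/(n-1)}$. We claim that for every $x\in M$,
\begin{equation}\label{eq-cap}
\frac{\vol\{y:\ d(x,y)\ge\pi/2+t\}}{\vol(M)}<\delta .
\end{equation}
By Myers' theorem $\diam(M)\le\pi$, so we may assume $t<\pi/2$. By the Bishop--Gromov theorem, the left hand side is at most the same ratio on the unit sphere. Since $\cos(t+u)\le\cos t\cos u$ for $0\le u\le\pi/2-t$, that ratio is
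\[
\frac{\int_t^{\pi/2}\cos^{n-1}u\,du}{2\int_0^{\pi/2}\cos^{n-1}u\,du}
\le\frac12\cos^{n-1}t\le\frac12e^{-(n-1)t^2/2}<\delta .
\]

Fix $r>\pi/2+t$. Choose $\varepsilon$ so small that $\varphi$ is $r$-local and $\varepsilon^2<r-\pi/2-t$. Let $\bar p_i=\mu_i/\vol(M)$. By (\ref{eq-cap}),
\begin{equation}\label{eq-uniform}
\sum_{j:\ d_{ij}\ge r}\bar p_j<\delta\qquad\text{for every }i.
\end{equation}
Let $L$ be the cone over a triangulation of $M$, and define $g:L\to\Delta$ by
\[
g(x,s)=(1-s)\varphi(x)+s\,\bar p,\qquad 0\le s\le1 .
\]
The product measure $g(x,s)\otimes g(x,s)$ is a convex combination of
\[
\varphi(x)\otimes\varphi(x),\qquad\varphi(x)\otimes\bar p,\qquad\bar p\otimes\varphi(x),\qquad\bar p\otimes\bar p .
\]
Each of these gives mass less than $\delta$ to $\{(i,j):d_{ij}\ge r\}$: the first because $\varphi$ is $r$-local, and the others by (\ref{eq-uniform}). So all values of $g$ are $r$-tight.

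By Theorem~\ref{thm-extension}, $\iota$ is null-homotopic in $N_{r/2}$. Thus $\FR(M)\le r/2$. Letting $r$ and $t$ decrease to their lower bounds, we obtain the theorem.
\end{proof}

\begin{rmrk}\label{rmrk-open}
We do not know whether the round sphere maximizes the filling radius among manifolds of a given volume, or whether Pu's theorem holds on $\RP^n$, even asymptotically. The factor $4/\pi$ is the ratio of the coefficient $2$ in (\ref{eq-c2}) to the mean distance, $\pi/2$, on the unit sphere. That coefficient is forced on us by (\ref{eq-loss}), which is asymptotically an equality on the sphere [Example~\ref{ex-loss}]. So a sharp result along these lines would need different constraints. We also do not know whether the error term in Theorem~\ref{thm-ricci} can be reduced to the one in (\ref{eq-katz}).
\end{rmrk}

\appendix
\section{Examples}

In this appendix we compare our bounds with the round metrics. By Stirling's formula, the unit sphere has
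\begin{equation}\label{eq-stirling}
\vol(S^n)=\frac{2\pi^{(n+1)/2}}{\Gamma\big(\frac{n+1}2\big)}=(\sqrt2+o(1))\Big(\frac{2\pi e}{n}\Big)^{n/2}.
\end{equation}

\begin{ex}\label{ex-sphere}
On the unit sphere, the bound in Theorem~\ref{thm-vol} is $4/\pi+o(1)$ times the filling radius. So the optimal constant $c_n$ in (\ref{eq-gromov}) satisfies
\[
\frac\pi4-o(1)\ \le\ c_n\sqrt{\frac{2\pi e}{n}}\ \le\ 1+o(1).
\]
\end{ex}

\begin{proof}
By (\ref{eq-stirling}) the bound equals $1+o(1)$. By (\ref{eq-katz}) the filling radius is $\pi/4+o(1)$.
\end{proof}

\begin{ex}\label{ex-rp}
On the round $\RP^n$, the bounds in Theorem~\ref{thm-sys} and Corollary~\ref{cor-essential} are respectively $4/\pi+o(1)$ and $6/\pi+o(1)$ times the systole.
\end{ex}

\begin{proof}
With curvature $1$, the systole is $\pi$ and $2\vol(\RP^n)=\vol(S^n)$. By (\ref{eq-stirling}) the two bounds equal $4+o(1)$ and $6+o(1)$.
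\end{proof}

\begin{ex}\label{ex-loss}
For the normalized volume measure on the unit sphere, with sums replaced by integrals and $\kappa=(2\pi e)^{-1/2}$, the first and last terms of (\ref{eq-loss}) agree up to $o(1)$.
\end{ex}

\begin{proof}
Here $H=\log\vol(S^n)$, so $2\sqrt n\,\sigma=2+o(1)$ by (\ref{eq-stirling}). The functions $Z_k(x)=\sqrt{n+1}\,x_k$, $k=1,\dots,n$, are orthonormal with mean zero. Let $X,Y$ be independent random points, and let $T=\langle X,Y\rangle$, so that $d(X,Y)=\pi/2-\arcsin T$. By symmetry,
\[
2\sum_{k=1}^n\mathbb E\big[d(X,Y)Z_k(X)Z_k(Y)\big]=-2n\,\mathbb E[T\arcsin T].
\]
Since $T\arcsin T=T^2+O(T^4)$, $\mathbb E\,T^2=1/(n+1)$ and $\mathbb E\,T^4=O(n^{-2})$, this equals $-2+o(1)$.
\end{proof}

\end{document}
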